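\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\stat}[2]{\par\medskip\noindent{\bf #1}~{\it #2}\par\medskip}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}
\title{\Large\bf Translating solitons of the flow by sub-affine-critical powers of the Gauss curvature in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
\small
{\bf Abstract:} We classify the translating solitons of the anisotropic $\alpha$-Gauss curvature flow in $\R^{n+1}$, for all $n\ge2$ and $0<\alpha<\frac1{n+2}$, in terms of closed shrinking solitons in $\R^n$. Every translator has a unique blow-down, which solves an $L_p$ Minkowski problem, and we describe all translators with a given blow-down. Such a classification was known for surfaces. We also show that if $\alpha$ is close to $\frac1{n+2}$, on either side, and the anisotropy is uniformly close to $1$, then a translator is determined up to translation by its second fundamental form at the tip.
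\end{minipage}
\end{center}

\section{\bf Introduction}

Throughout, $n\geq2$, $\Sp$ is the unit sphere of $\R^n$, and $\jb{x}=(1+|x|^2)^{1/2}$. Given $\alpha>0$ and a smooth positive function $f$ on $\mathbb S^n$, the anisotropic $\alpha$-Gauss curvature flow of convex hypersurfaces in $\R^{n+1}$ is
\begin{equation}\label{flow}
\partial_tX=-(f(\nu)\mathcal K)^\alpha\nu,
\end{equation}
where $\nu$ is the outer unit normal and $\mathcal K$ is the Gauss curvature. A {\it translator} is a smooth hypersurface which bounds a closed convex set and satisfies $(f(\nu)\mathcal K)^\alpha=-\nu\cdot e_{n+1}>0$. Its {\it tip} is the point where $\nu=-e_{n+1}$. Below the affine-critical power $\frac1{n+2}$, closed solutions of \eqref{flow} are expected to form type II singularities generically, and translators are the natural models for these; see \cite{CCK}. This leads to the following question.

\medskip
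\noindent{\bf Classification problem.} Describe all translators of \eqref{flow} when $0<\alpha<\frac1{n+2}$.
\medskip

For $\alpha<\frac1{n+1}$, the translators are exactly the graphs of the Legendre transforms of the entire convex solutions of
\begin{equation}\label{MA}
\det D^2v=g\quad\text{in }\R^n,
\end{equation}
where
\begin{equation}\label{g}
g(x)=\jb{x}^{\gamma}f\Big(\frac{(x,-1)}{\jb{x}}\Big),\qquad \gamma=\frac1\alpha-n-2;
\end{equation}
see Lemma 3.2. Translating the hypersurface amounts to adding an affine function to $v$.

We recall what is known for $f\equiv1$. When $\alpha>\frac12$, Urbas \cite{U} showed that translators correspond to bounded convex domains. When $\alpha=\frac1{n+2}$ they are paraboloids, by the theorem of J\"orgens, Calabi and Pogorelov, which Caffarelli and Li \cite{CL} extended to $g$ equal to $1$ outside a compact set. Chou and Wang \cite{CW} constructed infinitely many entire solutions of \eqref{MA} when $g$ lies between positive constants, and Jian and Wang \cite{JW} constructed infinitely many translators for $\alpha<\frac12$. For $n=2$ the classification problem was solved by B.~Choi, K.~Choi and S.~Kim \cite{CCK,CCK2,CCK3}. Their growth estimate and their proof that blow-downs are homogeneous build on the planar theory of Daskalopoulos and Savin \cite{DS}, and they use Andrews' list \cite{A} of shrinking curves. To our knowledge, for $n\geq3$ even the growth rate of a translator was unknown.

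In this paper we treat all dimensions and all $f$. Put
\[
a=2+\frac\gamma n,\qquad p=-n-\gamma,\qquad f_0(\theta)=f(\theta,0),
\]
and consider the $L_p$ Minkowski problem
\begin{equation}\label{Lp}
(a-1)\,h^{1-p}\det(\nabla^2h+hI)=f_0\quad\text{on }\Sp .
\end{equation}
Solutions are understood to be smooth and positive with $\nabla^2h+hI>0$, and are extended $1$-homogeneously to $\R^n$. They are the support functions of closed shrinking solitons in $\R^n$ for the power $\frac\alpha{1-\alpha}$ and the anisotropy $f_0$.

\stat{Theorem 1.1.}{Let $0<\alpha<\frac1{n+2}$ and let $v$ be an entire convex solution of \eqref{MA}, \eqref{g}. Then there is a solution $h$ of \eqref{Lp} such that $\lambda^{-a}v(\lambda x)\to h(x)^a/a$ in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$ as $\lambda\to\infty$.}

We call $h$ the {\it blow-down} of $v$. Let $dm_h=h\det(\nabla^2h+hI)\,d\theta$, which is $n$ times the cone-volume measure, and let $\Delta_h$ be the self-adjoint operator on $L^2(m_h)$ given by
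\[
-\int Y\Delta_hY\,dm_h=\int h\,(\nabla^2h+hI)^{-1}(\nabla Y,\nabla Y)\,dm_h .
\]
Up to a constant factor it is the Hilbert--Brunn--Minkowski operator of \cite{KM}. Let $N(h)$ and $d(h)$ be the numbers of eigenvalues of $-\Delta_h$, counted with multiplicity, which are respectively less than and equal to $n-p$. We call $h$ {\it integrable} if there is a continuous injective map from $\R^{d(h)}$ to the solutions of \eqref{Lp}, with the $C^2$ topology, whose image contains $h$. This is automatic if $d(h)=0$.

Two functions defined near infinity are {\it equivalent} if their difference is $O(|x|^{a-\delta})$ for some $\delta>0$. Entire solutions are given the metric $\sup|v-v'|/\jb{x}^a$.

\stat{Theorem 1.2.}{Let $0<\alpha<\frac1{n+2}$ and let $h$ be any solution of \eqref{Lp}. There is a set $W(h)$ of solutions of $\det D^2w=|x|^\gamma f_0(x/|x|)$ near infinity, each asymptotic to $h^a/a$, with the following properties.

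{\rm(i)} Every entire solution of \eqref{MA}, \eqref{g} with blow-down $h$ is equivalent to exactly one member of $W(h)$.

{\rm(ii)} For each member of $W(h)$, the entire solutions equivalent to it form a space homeomorphic to $\R^{N(h)}$.

{\rm(iii)} $W(h)$ is the stable set of a rest point of a continuous flow on $\R^{d(h)}$, and the rest point represents $h^a/a$. If $h$ is integrable, then $W(h)=\{h^a/a\}$, so the translators with blow-down $h$ form a copy of $\R^{N(h)}$.}

\stat{Remark 1.}{If $f\equiv1$ and $h$ is constant, then $N(h)$ is the total dimension of the spherical harmonics of the degrees $l$ with $l(l+n-2)<\frac1\alpha+n-2$. For $n=2$ this agrees with \cite{CCK}. We do not list the solutions of \eqref{Lp}, for which see \cite{A,AR,LL}, and we do not compute $W(h)$ when $h$ is not integrable.}

Near the critical power the answer is explicit, and it also covers powers slightly above $\frac1{n+2}$. In the next theorem $g$ need not have the form \eqref{g}.

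\stat{Theorem 1.3.}{There is $\epsilon_0>0$, depending only on $n$, with the following property. Let $|\gamma|\le\epsilon_0$, and let $g$ be smooth and positive with $|\log(g/\jb{x}^\gamma)|\le\epsilon_0$. Then for each positive definite matrix $A$ with $\det A=g(0)$, equation \eqref{MA} has exactly one entire convex solution with $v(0)=0$, $Dv(0)=0$ and $D^2v(0)=A$.}

Thus, if $|\frac1\alpha-n-2|\le\epsilon_0$ and $|\log f|\le\epsilon_0$, translators modulo translations are parametrized by the second fundamental form $A^{-1}$ at the tip. If $f\equiv1$, uniqueness shows that each of them has $n$ orthogonal hyperplanes of symmetry.

The basis of Theorems 1.1 and 1.2 is that the level sets of a solution cannot collapse at infinity.

\stat{Lemma 1.}{Let $0<\alpha<\frac1{n+2}$, and let $v$ be an entire convex solution of \eqref{MA}, \eqref{g} with $v(0)=0$ and $Dv(0)=0$. Then $C^{-1}|x|^a\le v(x)\le C|x|^a$ for $|x|\geq1$, where $C$ may depend on $v$.}

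Our strategy has a parallel in the work of Chen, Feng and Liu \cite{CFL} on the logarithmic Minkowski problem in $\R^3$. They normalize a solution by John's lemma and exclude degenerate blow-downs by estimating one measure in two ways, on the body and on its normals. Uniqueness near constant data then follows from compactness, rigidity for constant data, and linearization. Theorem 1.3 is modelled on this last step. For Lemma 1 we work with the level sets of $v$. A first comparison of measures, in the manner of Caffarelli \cite{C3}, keeps the origin away from the boundary of a level set. A second one shows that a thin level set carries much more mass than a round one. The excess is ruled out, in every dimension, by the monotonicity formula of Collins and Tong \cite{CT}. They introduced it to study blow-ups and roundness of sections in optimal transport; see also \cite{JMSTX} for monotonicity in the Monge--Amp\`ere obstacle problem.

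Uniqueness of the blow-down is proved by Simon's method \cite{S}. For Theorem 1.2 we combine a centre manifold reduction on a cylinder (cf.\ \cite{M}) with barriers in the spirit of \cite{CL}. As in \cite{CCK,CCK2}, the parameters come from slowly growing Jacobi fields. Theorem 1.3 is proved by blowing down the difference of two solutions.

\stat{Remark 2.}{Theorem 1.3 fails without a restriction on $\gamma$. If $f\equiv1$, $\alpha<\frac1{2n+5}$ and $h$ is constant, then $N(h)$ exceeds the dimension of the set of admissible $2$-jets at the origin. By Theorem 1.2 and invariance of domain, two distinct solutions share a $2$-jet.}

Section 2 collects the facts we use, and Section 3 proves Lemma 1. Theorems 1.1, 1.2 and 1.3 are proved in Sections 4, 5 and 6.

\section{\bf Preliminaries}

We write $B_r$ for the ball of radius $r$ about the origin, $|K|$ for volume, $K^\circ$ for the polar set, and $(w^{ij})$ for the inverse of $D^2w$. By John's lemma, a bounded open convex set $S$ satisfies $b+E\subset S\subset b+nE$ for some point $b$ and some ellipsoid $E$ centred at the origin.

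We use the following results on convex Alexandrov solutions of $\det D^2w=G$; a general reference is \cite{F}.

\medskip
\noindent{\bf(F1)} The comparison principle holds, and Monge--Amp\`ere measures converge weakly under locally uniform convergence. Solutions in a ball with zero boundary values converge uniformly when their right-hand sides converge in $L^1$. On a bounded smooth uniformly convex domain, the Dirichlet problem with smooth data and $G>0$ has a solution that is smooth up to the boundary \cite{CNS}.

\noindent{\bf(F2)} (Caffarelli \cite{C1,C2}) Let $G$ be smooth and positive in an open set $\Omega$. The contact set of $w$ with a supporting affine function is a point or has no extreme point in $\Omega$. Strictly convex solutions are smooth. If solutions $w_j$ converge locally uniformly to a strictly convex $w$, and $G_j\to G$ in $C^\infty_{\rm loc}$, then $w_j\to w$ in $C^\infty_{\rm loc}$. If $\Omega$ is convex, $B_1\subset\Omega\subset B_C$, $w=0$ on $\partial\Omega$ and $G,1/G,|DG|\le C$, then $-w(0)$ and the eigenvalues of $D^2w(0)$ lie between positive constants depending only on $n$ and $C$.

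\noindent{\bf(F3)} (J\"orgens, Calabi, Pogorelov; see \cite{CL}) Entire solutions with $G$ a positive constant are quadratic polynomials.
\medskip

By (F2), entire solutions with smooth positive $G$ are strictly convex and smooth. Indeed, a contact set without extreme points contains a line, and then the Monge--Amp\`ere measure vanishes.

From now on $g$ is smooth and
\begin{equation}\label{pinch}
C_0^{-1}\jb{x}^\gamma\le g\le C_0\jb{x}^\gamma,\qquad\gamma>-1 .
\end{equation}
We put $d\mu=g\,dx$. The constants in $\lesssim$, $\gtrsim$ and $\approx$ depend only on $n,C_0,\gamma$, and are locally uniform in $\gamma$. Let $M(K)=\sup_K\jb{x}$. Since $\jb{x}$ is the norm of the affine map $x\mapsto(1,x)$,
\begin{equation}\label{M}
M(q+\Lambda K)\le2\Lambda M(q+K)\qquad\text{if }0\in K,\ \Lambda\geq1 .
\end{equation}

\stat{Lemma 2.1.}{If $K$ is bounded and convex with non-empty interior, then $\mu(K)\approx|K|M(K)^\gamma$.}

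{\bf Proof.} Write $M=M(K)$. As $\gamma>-1$, it suffices to show that $|K\cap\{\jb{x}<\tau M\}|\le4n\tau|K|$ for $0<\tau\le\frac12$. Take $z\in\overline K$ with $\jb{z}=M$ and put $\ell(x)=(1+x\cdot z)/M$. Then $|\ell(x)|\le\jb{x}$ and $\ell(z)=M$. If the set in question is non-empty, then ${\rm osc}_K\ell\geq M/2$. Inscribing in $K$ the double cone over a slice, we see that the distribution of $\ell$ on $K$ has density at most $n|K|/{\rm osc}_K\ell\le2n|K|/M$. Now integrate over $|\ell|<\tau M$.\qed

Let $w$ be smooth on an open convex set $\Omega$, with $D^2w>0$. A {\it section} is a non-empty set $S=\{w<\ell\}\Subset\Omega$ with $\ell$ affine. Its slope is $q=D\ell$ and its height is $t=\max(\ell-w)$. For $z\in S$, convexity and comparison with a cone give
\begin{equation}\label{cone}
Dw(z)\in q+t(S-z)^\circ,\qquad q+(\ell-w)(z)\,{\rm int}(S-z)^\circ\subset Dw(S).
\end{equation}

\section{\bf A priori estimate}

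We first show that the deep points of a section stay away from its boundary. This is needed both for \eqref{MA} and for the dual equation.

\stat{Lemma 3.1.}{Suppose that $\det D^2w=g$ or that $g(Dw)\det D^2w=1$. Let $S=\{w<\ell\}$ be a section of height $t$, and let $(\ell-w)(z)\geq t/2$. Then $z+c(S-S)\subset S$ for a constant $c\approx1$.}

{\bf Proof.} The map $Dw$ carries $\mu_1$ to $\mu_2$, where $(\mu_1,\mu_2)$ is $(\mu,dx)$ or $(dx,\mu)$. Let $b+E\subset S\subset b+nE$, and set
\[
K=q+2tE^\circ,\qquad K'=q+\tfrac t2(S-z)^\circ .
\]
By \eqref{cone}, $Dw(b+\frac12E)\subset K$ and ${\rm int}\,K'\subset Dw(S)$. Lemma 2.1 and \eqref{M} give
\[
\mu_2(K')\le\mu_1(S)\lesssim\mu_1(b+\tfrac12E)\le\mu_2(K).
\]
Let $\Lambda$ be the least number with $(S-z)^\circ\subset\Lambda E^\circ$, and suppose $\Lambda\geq4$. The set $(S-z)^\circ$ contains $\frac1{2n}E^\circ$ and a point of $\partial(\Lambda E^\circ)$. Hence $|K'|\gtrsim\Lambda|K|$, and $M(K)\lesssim M(K')\lesssim\Lambda M(K)$ by \eqref{M}. So Lemma 2.1 also gives
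\[
\mu_2(K')\gtrsim\Lambda^{\min\{1,1+\gamma\}}\mu_2(K).
\]
Therefore $\Lambda\lesssim1$. The lemma follows from $\Lambda^{-1}E\subset\overline S-z$ and $S-S\subset2nE$.\qed

If $\det D^2v=g$, $v(0)=0$ and $Dv(0)=0$, we write $S_t=\{v<t\}$. As long as these sets are sections, Lemma 3.1 gives
\begin{equation}\label{bal}
c(S_t-S_t)\subset S_t,\qquad(1+c)S_t\subset S_{2t}.
\end{equation}
By the first inclusion and John's lemma, $TB_1\subset S_t\subset TB_C$ for a linear map $T$ and a constant $C\approx1$. We say that $T$ {\it normalizes} $S_t$.

\stat{Lemma 3.2.}{For $\alpha<\frac1{n+1}$, translators are exactly the graphs of the Legendre transforms of the entire convex solutions of \eqref{MA}, \eqref{g}.}

For $f\equiv1$, the fact that translators are entire graphs is in \cite{JW}.

\medskip
{\bf Proof.} All normals of a translator point downwards. So it is the graph of a smooth function $u$ over an open convex set, with $D^2u>0$ and $u\to\infty$ at the boundary. The soliton equation reads $g(Du)\det D^2u=1$. It is thus enough to prove the following: if $w$ solves either equation of Lemma 3.1 in $\Omega$ and tends to $\infty$ at $\partial\Omega$, then $\Omega=Dw(\Omega)=\R^n$.

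Fix $y\in\Omega$, and let $S$ be the section of slope $q=Dw(y)$ and height $t$. These sections exhaust $\Omega$ as $t\to\infty$, so $y+c(\Omega-\Omega)\subset\Omega$ by Lemma 3.1. As $y$ is arbitrary, $\Omega=\R^n$. For large $t$, Lemma 3.1 applies to all $z\in B_1$, and \eqref{cone} gives $Dw(B_1)\subset q+\frac tc(S-S)^\circ$. Using \eqref{cone} again,
\[
Dw(\R^n)\supset q+\tfrac t2(S-S)^\circ\supset q+\tfrac c4\big(Dw(B_1)-Dw(B_1)\big).
\]
So $Dw(\R^n)$ contains a ball of fixed radius about each of its points, and equals $\R^n$.\qed

{\bf Proof of Lemma 1.} Here $\gamma>0$. For $t\geq1$ put $R=M(S_t)$. Let $\kappa=n-\frac na$, and note that
\[
n+\gamma=n(a-1)=a\kappa,\qquad2\kappa=n+\frac\gamma a .
\]
We estimate $\mu(S_t)$ in two ways.

{\bf Step 1: the lower bound.} By \eqref{cone} and John's lemma,
\begin{equation}\label{alex}
t^n|S_t^\circ|\le\mu(S_t),\qquad|S_t||S_t^\circ|\gtrsim1 .
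\end{equation}
Since $\mu(S_t)\approx|S_t|R^\gamma$, we obtain
\begin{equation}\label{low}
t^nR^\gamma\lesssim\mu(S_t)^2\lesssim R^{2n+2\gamma}.
\end{equation}
In particular $R\gtrsim t^{1/a}$ and $\mu(S_t)\gtrsim t^\kappa$.

{\bf Step 2: the upper bound.} We derive the formula of \cite{CT} in the form we need. Let $P=x\cdot Dv$, $U_t=\{P<t\}$ and $m(t)=\mu(U_t)$. From $v(x)\le P(x)\le v(2x)$ we get $\frac12S_t\subset U_t\subset S_t$, and so $m(t)\approx\mu(S_t)$. Since $x\cdot DP=P+v_{ij}x_ix_j>0$ for $x\neq0$, the boundary $\partial U_t$ is smooth. The measure $d\sigma_t=g|DP|^{-1}d\mathcal H^{n-1}$ on $\partial U_t$ has mass $m'(t)$.

Apply the divergence theorem in $U_t$ to the vector fields $gx_i$ and $gv^{ij}v_j$. The cofactor matrix $gv^{ij}$ is divergence free, so
\[
(n+\gamma+e)m=\int(t+v_{ij}x_ix_j)\,d\sigma_t,\qquad nm=\int(t+v^{ij}v_iv_j)\,d\sigma_t,
\]
where $e(t)=m^{-1}\int_{U_t}(x\cdot Dg-\gamma g)\,dx$. Put $Z=D(P-av)$. Then
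\[
v^{ij}Z_iZ_j=v_{ij}x_ix_j-2(a-1)P+(a-1)^2v^{ij}v_iv_j ,
\]
and hence $\int v^{ij}Z_iZ_j\,d\sigma_t=(a^2\kappa+e)m-a^2tm'$. That is,
\begin{equation}\label{mono}
a^2\frac d{dt}\log(t^{-\kappa}m)=\frac et-\frac1{tm}\int v^{ij}Z_iZ_j\,d\sigma_t .
\end{equation}
By \eqref{g}, $|x\cdot Dg-\gamma g|\le C\jb{x}^{\gamma-1}\le CR^{\gamma-\delta}$ in $S_t$, where $\delta=\min\{\gamma,1\}$. Step 1 gives $|e|\le CR^{-\delta}\le Ct^{-\delta/a}$, so $e/t$ is integrable on $(1,\infty)$. Integrating \eqref{mono} and recalling that $m\gtrsim t^\kappa$, we find
\begin{equation}\label{up}
\mu(S_t)\le Ct^\kappa,\qquad\int_{\{P>1\}}P^{-1-\kappa}\,v^{ij}Z_iZ_j\,g\,dx<\infty .
\end{equation}

{\bf Step 3: comparison.} By \eqref{low} and \eqref{up}, $R^\gamma\le Ct^{\gamma/a}$. Since $\gamma>0$, we get $R\le Ct^{1/a}$. Let $r={\rm dist}(0,\partial S_t)$. The set $S_t^\circ$ contains $B_{1/R}$ and a point of norm $1/r$, so \eqref{alex} gives $t^nr^{-1}R^{1-n}\le Ct^\kappa$. Hence $r\geq C^{-1}t^{1/a}$. Thus $B_{t^{1/a}/C}\subset S_t\subset B_{Ct^{1/a}}$ for all $t\geq1$, which proves the lemma.\qed

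\section{\bf Proof of Theorem 1.1}

We may assume $v(0)=0$ and $Dv(0)=0$. Put $v_\lambda(x)=\lambda^{-a}v(\lambda x)$.

\stat{Lemma 4.1.}{Every sequence $\lambda_j\to\infty$ has a subsequence along which $v_{\lambda_j}\to h^a/a$ in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$, for some solution $h$ of \eqref{Lp}.}

{\bf Proof.} By Lemma 1, a subsequence converges locally uniformly to a convex function $V$ comparable to $|x|^a$. The right-hand sides $\lambda^{-\gamma}g(\lambda x)$ converge to $|x|^\gamma f_0(x/|x|)$, smoothly away from $0$. Contact sets of $V$ are compact, and one with more than one point would have an extreme point other than $0$. So by (F2), $V$ is strictly convex and the convergence is smooth away from $0$.

The integral in \eqref{up} is scale invariant, and its tails tend to zero. Hence $D(x\cdot DV-aV)=0$ in $\R^n\setminus\{0\}$. Letting $x\to0$ gives $x\cdot DV=aV$. So $V=h^a/a$, where $h$ is positive and $1$-homogeneous with convex sublevel sets, hence convex. Finally,
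\begin{equation}\label{hess}
D^2V=h^{a-1}D^2h+(a-1)h^{a-2}Dh\otimes Dh,
\end{equation}
whose determinant on $\Sp$ is the left side of \eqref{Lp}.\qed

Fix a solution $h$ of \eqref{Lp} and let $V=h^a/a$. We use the coordinates $s=\log h(x)$, $\theta=x/|x|$ on the cylinder $\R\times\Sp$. By \eqref{hess} and \eqref{Lp},
\[
D^2V=e^{as}\Big((a-1)ds^2+\frac{\nabla^2h+hI}h\Big),\qquad\det D^2V\,dx=(a-1)e^{(n+\gamma)s}ds\,dm_h .
\]
The operator $V^{ij}\partial_{ij}$ is the weighted Laplacian of this metric and this measure, because the cofactor matrix is divergence free. Therefore
\begin{equation}\label{lin}
V^{ij}w_{ij}=e^{-as}\Big(\frac{w_{ss}+(n+\gamma-a)w_s}{a-1}+\Delta_hw\Big).
\end{equation}
Write $v=V(1+\varphi)$. Then \eqref{MA} becomes
\begin{equation}\label{cyl}
\cF[\varphi]:=a(a-1)\Big(\frac{\det D^2(V(1+\varphi))}{\det D^2V}-1\Big)=\rho,
\end{equation}
where $\rho=a(a-1)(g/\det D^2V-1)$. By \eqref{g}, $\rho$ and all its derivatives are $O(e^{-s})$ for $s\geq0$. The expression $\cF[\varphi]$ is a polynomial in the $2$-jet $J\varphi$, with smooth coefficients independent of $s$. By \eqref{lin} and $na=n-p$, we have $\cF[\varphi]=\cL\varphi-Q(\theta,J\varphi)$, where $Q$ contains only terms of degree at least two and
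\[
\cL=\partial_s^2+b\,\partial_s+(a-1)(\Delta_h+n-p),\qquad b=n+\gamma+a>0 .
\]

For a small function $\psi$ on $\Sp$, put $\tilde h=h(1+\psi)^{1/a}$ and
\[
\cE(\psi)=a^2\int_{\Sp}\Big(\frac{a-1}n\,\tilde h\det(\nabla^2\tilde h+\tilde hI)-\frac1pf_0\tilde h^p\Big)d\theta .
\]
By the first variation formula for volume, the $L^2(m_h)$-gradient of $\cE$ is
\begin{equation}\label{grad}
\cE'(\psi)=(1+\psi)^{\frac pa-1}\cF[\psi],
\end{equation}
where $\psi$ is regarded as a function on the cylinder independent of $s$.

\stat{Lemma 4.2.}{There is $\sigma\in(0,1]$ such that $|\cE(\psi)-\cE(0)|\le C\|\cE'(\psi)\|_{C^{1/2}}^{1+\sigma}$ whenever $\|\psi\|_{C^{2,1/2}}$ is small.}

{\bf Proof.} This is Simon's reduction \cite{S}. Let $\Pi$ be the orthogonal projection onto $\ker(\Delta_h+n-p)$. The analytic map $\cE'+\Pi:C^{2,1/2}\to C^{1/2}$ has invertible derivative at $0$, and so has an analytic local inverse $\Psi$. Put $\omega=\|\cE'(\psi)\|_{C^{1/2}}$ and $\psi_0=\Psi(\Pi\psi)$. As $\psi=\Psi(\Pi\psi+\cE'(\psi))$, we have $\|\psi-\psi_0\|_{C^{2,1/2}}\le C\omega$. Hence $\|\cE'\|_{C^{1/2}}\le C\omega$ on the segment from $\psi_0$ to $\psi$, and $|\cE(\psi)-\cE(\psi_0)|\le C\omega^2$. On the finite-dimensional kernel, the analytic function $\cE\circ\Psi$ has gradient at most $C\omega$ at $\Pi\psi$. The \L ojasiewicz gradient inequality gives $|\cE(\psi_0)-\cE(0)|\le C\omega^{1+\sigma}$.\qed

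{\bf Proof of Theorem 1.1.} Let $h$ be one of the limits in Lemma 4.1, and write $\varphi(s)=\varphi(s,\cdot)$. Then $\varphi(s_j)\to0$ smoothly for some $s_j\to\infty$. Lemma 4.1 also shows that, for $s\geq0$, all derivatives of $\varphi$ are bounded and \eqref{cyl} is uniformly elliptic, and that $\varphi_s\to0$ as $s\to\infty$. With $\|\cdot\|$ the norm of $L^2(m_h)$, define $\Theta>0$ by
\[
\Theta(s)^2=\int_{s-1}^{s+1}\|\varphi_s\|^2+e^{-s}.
\]
Then $\Theta\to0$. Differentiating \eqref{cyl} in $s$ and using interior estimates, we see that $\varphi_s$ and its derivatives of order at most three are bounded by $C\Theta(s)$ on $\{s\}\times\Sp$.

Let $\epsilon>0$ be small. Let $I\subset[s_0,\infty)$ be a compact interval on which $\|\varphi(s)\|_{C^{2,1/2}}\le\epsilon$, where $s_0$ is so large that $\Theta\le\epsilon$ on $[s_0,\infty)$. Separate in \eqref{cyl} the terms containing an $s$-derivative, and use \eqref{grad}. On $I$ this gives
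\[
|\varphi_{ss}+b\varphi_s+\cE'(\varphi(s))|\le C\epsilon\Theta,\qquad\|\cE'(\varphi(s))\|_{C^{1/2}}\le C\Theta,
\]
with $C$ independent of $\epsilon$. By this and Lemma 4.2, the function $H=\frac12\|\varphi_s\|^2+\cE(\varphi(s))-\cE(0)$ satisfies
\[
H'\le-b\|\varphi_s\|^2+C\epsilon\Theta^2,\qquad|H|\le C\Theta^{1+\sigma}.
\]
For $s'<s''$ in $I$ we also have $\int_{s'}^{s''}\Theta^2\le2\int_{s'}^{s''}\|\varphi_s\|^2+2\Theta(s')^2+2\Theta(s'')^2$. Integrating $H'$ and fixing $\epsilon$ small, we obtain
\[
\int_{s'}^{s''}\Theta^2\le C\big(\Theta(s')^{1+\sigma}+\Theta(s'')^{1+\sigma}\big).
\]
Let $s_*$ minimize $\Theta$ on $I$, and put $y(s)=|\int_{s_*}^s\Theta^2|$. Then $y\le C\Theta^{1+\sigma}$, so $\Theta=|y'|/\Theta\le C|y'|y^{-1/(1+\sigma)}$. Integrating on each side of $s_*$ gives
\[
\int_I\|\varphi_s\|_{C^{2,1/2}}\le C\int_I\Theta\le C\max_I\Theta^\sigma,
\]
with $C$ independent of $I$.

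Take $I$ with left endpoint $s_j$, where $j$ is large. The last estimate shows that $\|\varphi(s)\|_{C^{2,1/2}}$ never reaches $\epsilon$ for $s\geq s_j$, and that $\varphi(s)$ converges as $s\to\infty$. The limit is $0$, and the convergence is smooth by Lemma 4.1.\qed

\section{\bf Proof of Theorem 1.2}

Let $h$ be any solution of \eqref{Lp}, and keep the notation of Section 4. If $-\Delta_hY=\lambda_jY$ and $Y\neq0$, then $\cL(e^{\beta s}Y)=0$ exactly when
\[
(\beta+a)(\beta+n+\gamma)=(a-1)\lambda_j .
\]
We call the roots $\beta_j^\pm$ the {\it exponents}. Since $\lambda_j\geq0$ and $n+\gamma>a$, they are real, with $\beta_j^-\le-(n+\gamma)<-a\le\beta_j^+$. Moreover $\beta_j^+$ has the sign of $\lambda_j-(n-p)$. Fix $\eta$ with $0<2\eta<\min\{1,n+\gamma-a\}$ such that $[-\eta,\eta]$ contains no non-zero exponent.

For $\beta_1\le\beta_2$, let $X^k(\beta_1,\beta_2)=(e^{\beta_1s}+e^{\beta_2s})H^k(\R\times\Sp)$ with the induced norm, and let $X^k(\beta)=X^k(\beta,\beta)$. Fix a smooth function $\zeta(s)$ equal to $0$ for $s\le0$ and to $1$ for $s\geq1$.

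\stat{Lemma 5.1.}{If $\beta_1,\beta_2$ are not exponents, then $\cL:X^2(\beta_1,\beta_2)\to X^0(\beta_1,\beta_2)$ has a bounded right inverse $\mathcal G$. Its kernel is spanned by the solutions $e^{\beta s}Y$ with $\beta_1<\beta<\beta_2$.}

{\bf Proof.} The kernel is found by expanding in eigenfunctions. If $\beta_1=\beta_2=\beta$, we also take the Fourier transform in $s$. Then $\cL$ becomes multiplication by $(\beta+i\tau-\beta_j^+)(\beta+i\tau-\beta_j^-)$, whose modulus is at least $c(1+\tau^2+\lambda_j)$. So $\cL$ is invertible. In general, invert $\cL$ separately on $\zeta r\in X^0(\beta_2)$ and on $(1-\zeta)r\in X^0(\beta_1)$.\qed

We shall mainly use the four spaces
\begin{equation}\label{four}
X^2(-a-\eta),\qquad X^2(-\eta),\qquad X^2(-\eta,\eta),\qquad X^2(-a-\eta,-\eta).
\end{equation}
On these the kernel of $\cL$ has dimension $0$, $0$, $d(h)$ and $N(h)$ respectively.

Let $Q_\epsilon(\theta,\xi)=\zeta(2-|\xi|/\epsilon)Q(\theta,\xi)$. It agrees with $Q$ for $|\xi|\le\epsilon$ and is $C\epsilon$-Lipschitz in $\xi$. On the whole cylinder we consider the two equations
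\begin{align}
\cL\varphi&=Q_\epsilon(\theta,J\varphi)+\zeta\rho,\label{E1}\\
\cL\varphi&=Q_\epsilon(\theta,J\varphi).\label{E0}
\end{align}
The {\it error} of a function in either equation is the right side minus the left side. A function is {\it decaying} if its $H^2$ norm on $[s,s+1]\times\Sp$ tends to $0$ as $s\to+\infty$.

\stat{Lemma 5.2.}{For small $\epsilon$, the following hold for each of \eqref{E1} and \eqref{E0}.

{\rm(a)} Let $X^2$ be one of the spaces \eqref{four}, and let $\varphi_0\in H^2_{\rm loc}$ have error $e_0$ in the corresponding space $X^0$. Then the solutions in $\varphi_0+X^2$ are in bi-Lipschitz correspondence with the kernel of $\cL$ on $X^2$. If the kernel is trivial, the unique solution satisfies $\|\varphi-\varphi_0\|_{X^2}\le C\|e_0\|_{X^0}$.

{\rm(b)} A decaying solution tends to $0$ with all its derivatives as $s\to+\infty$. This convergence is uniform for uniformly decaying families.}

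{\bf Proof.} (a) The function $\varphi_0+w$, with $w\in X^2$, is a solution if and only if
\[
w=k+\mathcal G\big(e_0+Q_\epsilon(\theta,J\varphi_0+Jw)-Q_\epsilon(\theta,J\varphi_0)\big)
\]
for some $k$ in the kernel, and then $k=w-\mathcal G\cL w$. For small $\epsilon$, the right side is a contraction in $w$ with constant $\frac12$.

(b) Suppose $\varphi\in W^{2,q}_{\rm loc}$. In local coordinates, its difference quotients satisfy linear equations whose coefficients differ from those of $\cL$ by at most $C\epsilon$. The right-hand sides are controlled in $L^q$ by $J\varphi$ and $\nabla(\zeta\rho)$. If $\epsilon$ is small in terms of $q$, the interior $W^{2,q}$ estimate gives a local $W^{3,q}$ bound for $\varphi$. Starting from $q=2$ and using the Sobolev inequality, we reach $q>n$ in a number of steps depending only on $n$. Thus $J\varphi\to0$ in a H\"older norm, and Schauder estimates do the rest.\qed

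We fix such an $\epsilon$. By (b), decaying solutions of \eqref{E1} and \eqref{E0} satisfy $\cF[\varphi]=\rho$ and $\cF[\varphi]=0$ respectively for large $s$. If $\varphi$ and $\varphi'$ tend to $0$ with all derivatives, then $y=\varphi-\varphi'$ satisfies
\begin{equation}\label{diff}
\cL y-\mathcal B\cdot Jy=\cF[\varphi]-\cF[\varphi'],
\end{equation}
where $\mathcal B\to0$ with all derivatives. Interior estimates for \eqref{diff} allow us to pass between integral and pointwise bounds for $y$ and its derivatives, and we do so freely.

The next lemma turns solutions near infinity into entire ones.

\stat{Lemma 5.3.}{Let $\varphi$ be a decaying solution of \eqref{E1}, and let $w=V(1+\varphi)$. There is an entire solution $v$ of \eqref{MA} with $|v-w|\le C|x|^{-2\eta}$ for $|x|\geq C$. The constant is uniform for uniformly decaying families.}

{\bf Proof.} Put $\psi=h^{-2\eta}$. By \eqref{lin} and the choice of $\eta$, $V^{ij}\psi_{ij}$ is a negative multiple of $h^{-a-2\eta}$. So there is $R_0$ such that on $\{h\geq R_0\}$ we have $D^2w>0$, $\det D^2w=g$ and
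\[
w^{ij}\psi_{ij}\le-ch^{-a-2\eta},\qquad|(D^2w)^{-1}D^2\psi|\le Ch^{-a-2\eta}.
\]
Hence there is $\delta_0>0$ such that $w-\tau\psi$ is a locally convex subsolution of \eqref{MA} wherever $h\geq R_0$ and $0\le\tau h^{-a-2\eta}\le\delta_0$. Redefine $w$ on $\{h<R_0\}$ so that it is smooth on $\R^n$. For large $C_1$, the function $w+C_1\jb{x}$ is a convex subsolution on all of $\R^n$.

For $R>2R_0$, let $v_R$ solve \eqref{MA} in $\{h<R\}$ with boundary values $w$. We bound $v_R-w$ independently of $R$.

Let $A\geq0$ be the maximum of $(v_R-w)/\psi$ on $\{R_0\le h\le R\}$. There $w^{ij}(v_R-w)_{ij}\geq0$, by the arithmetic-geometric mean inequality. So if $A>0$, the maximum is attained on $\{h=R_0\}$. By convexity, the value of $v_R$ at that point is at most $\max_{\{h=2R_0\}}v_R$. Hence $AR_0^{-2\eta}\le C+A(2R_0)^{-2\eta}$, and $A\le C$.

Next let $m=\max(w-v_R)\geq0$ and $r=R_0+(m/\delta_0)^{1/a}$. If $r<R$, comparison with $w-mr^{2\eta}\psi$ gives
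\[
w-v_R\le m(r/h)^{2\eta}\quad\text{on }\{r\le h\le R\}.
\]
In all cases, comparison with $w+C_1\jb{x}$ on $\{h\le\min\{2r,R\}\}$ now yields $m\le2^{-2\eta}m+Cr$. Since $a>1$, this bounds $m$, and hence $r$.

Thus $|v_R-w|\le C\psi$ outside a fixed ball. A subsequence of the $v_R$ converges as $R\to\infty$ to the required solution.\qed

{\bf Proof of Theorem 1.2.} We proceed in five steps.

{\bf Step 1: the set $W(h)$.} By Lemma 5.2(a) with $\varphi_0=0$, the solutions of \eqref{E0} in $X^2(-\eta,\eta)$ form a space $\mathcal C$ homeomorphic to $\R^{d(h)}$. Translation in $s$ is a continuous flow on $\mathcal C$ with rest point $0$. The weight is comparable to $e^{\eta|s|}$, so the orbit of $z\in\mathcal C$ tends to $0$ exactly when $z$ is decaying. Let $W(h)$ be the set of these $z$, where $z$ represents the function $V(1+z)$ near infinity.

If $h$ is integrable, the nearby solutions $\tilde h$ of \eqref{Lp} give rest points $(\tilde h/h)^a-1\in\mathcal C$. By invariance of domain these fill a neighbourhood of $0$. No other orbit can then tend to $0$. This proves (iii).

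{\bf Step 2: distinct members of $W(h)$ are inequivalent.} Let $z,z'\in W(h)$, and suppose that $y=z-z'=O(e^{-2\delta s})$ as $s\to\infty$, where $0<\delta<\eta$. Then $\zeta y\in X^2(-\eta,-\delta)$. With $\mathcal B$ as in \eqref{diff}, let $\cL_T=\cL-1_{\{s>T\}}\mathcal B\cdot J$. By Lemma 5.1, for large $T$ this operator is invertible both on $X^2(-\eta)$ and on the larger space $X^2(-\eta,-\delta)$. Since $\cL_T(\zeta y)$ has compact support, $\zeta y\in X^2(-\eta)$. Hence $y\in X^2(-\eta)$, and $y=0$ by Lemma 5.2(a).

{\bf Step 3: passage to the cylinder.} Let $v=V(1+\varphi_v)$ be an entire solution with blow-down $h$. The error of $\zeta\varphi_v$ in \eqref{E1} has compact support. So \eqref{E1} has a unique solution
\begin{equation}\label{hat}
\hat\varphi_v\in\zeta\varphi_v+X^2(-a-\eta).
\end{equation}
We claim that $v\mapsto\hat\varphi_v$ is a bijection onto the set $\mathcal S$ of decaying solutions of \eqref{E1} in $X^2(-a-\eta,\eta)$.

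Clearly $\hat\varphi_v\in\mathcal S$. If $\hat\varphi_v=\hat\varphi_{v'}$, then $v-v'=O(|x|^{-\eta})$, and $v=v'$ by the comparison principle. Given $\varphi\in\mathcal S$, Lemma 5.3 provides $v$ with $\varphi_v-\varphi=O(e^{-(a+2\eta)s})$. Then $v$ has blow-down $h$ and $\zeta\varphi_v-\varphi\in X^2(-a-\eta)$, so $\hat\varphi_v=\varphi$.

{\bf Step 4: the equivalence classes.} The error of $\zeta\varphi_v$ in \eqref{E0} vanishes for $s\le0$ and equals $-\rho$ for large $s$. So \eqref{E0} has a unique solution
\begin{equation}\label{zv}
z_v\in\zeta\varphi_v+X^2(-\eta).
\end{equation}
It belongs to $W(h)$, and $v-V(1+z_v)=O(|x|^{a-\eta})$. Together with Step 2 this proves (i).

Now fix $z\in W(h)$. By \eqref{hat} and \eqref{zv}, $z_v=z$ if and only if
\[
\hat\varphi_v\in\zeta z+X^2(-a-\eta,-\eta).
\]
The error of $\zeta z$ in \eqref{E1} vanishes for $s\le0$ and equals $\rho$ for $s\geq1$. By Lemma 5.2(a), the solutions of \eqref{E1} in this affine space are parametrized by $k\in\R^{N(h)}$. They all lie in $\mathcal S$. By Step 3 we obtain a bijection $k\mapsto v^k$ from $\R^{N(h)}$ onto the entire solutions equivalent to $V(1+z)$.

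{\bf Step 5: continuity.} Let $k_j\to k$, and write $v_j=v^{k_j}$. Then $\hat\varphi_{v_j}-\hat\varphi_{v^k}\to0$ in $X^2(-a-\eta,-\eta)$, so the $\hat\varphi_{v_j}$ decay uniformly. By Lemma 5.3 and Step 3,
\[
|v_j-V(1+\hat\varphi_{v_j})|\le C|x|^{-2\eta}\quad\text{for }|x|\geq C,
\]
with $C$ independent of $j$. Any locally uniform subsequential limit of the $v_j$ therefore differs from $v^k$ by $O(|x|^{-2\eta})$, and so equals $v^k$. As $v_j-V=o(|x|^a)$ uniformly in $j$, we get $v_j\to v^k$ in the metric.

Conversely, suppose $v_j=v^{k_j}\to v^k$ in the metric. By (F2), the convergence is smooth on compact sets, and $J\varphi_{v_j}\to0$ as $s\to\infty$, uniformly in $j$. So the errors used to define \eqref{hat} and \eqref{zv} are bounded in $X^0(-a-\eta)$ and $X^0(-\eta)$ respectively. By Lemma 5.2(a), $\hat\varphi_{v_j}-\zeta z$ is bounded in $X^2(-a-\eta,-\eta)$, and hence $k_j$ is bounded. Since $k\mapsto v^k$ is continuous and injective, $k_j\to k$. This proves (ii).\qed

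\section{\bf Proof of Theorem 1.3}

In the next two lemmas, $(g_j,\gamma_j)$ satisfy the hypotheses of Theorem 1.3 with $\epsilon_j\to0$ in place of $\epsilon_0$. We pass to subsequences freely.

\stat{Lemma 6.1.}{Let $T_j$ be invertible linear maps and $M_j=M(T_jB_1)$. Along a subsequence, $M_j^{-\gamma_j}g_j\circ T_j\to1$ in $L^1_{\rm loc}(\R^n)$, and locally uniformly outside a hyperplane.}

{\bf Proof.} The affine maps $\ell_j(x)=(1,T_jx)/M_j$ satisfy $\sup_{B_1}|\ell_j|=1$, so we may assume that they converge to a non-zero affine map $\ell$. The functions in the lemma equal $|\ell_j|^{\gamma_j}e^{O(\epsilon_j)}$, and they tend to $1$ locally uniformly where $\ell\neq0$. They are bounded in $L^2_{\rm loc}$ by Lemma 2.1 with exponent $2\gamma_j$. Hence they converge in $L^1_{\rm loc}$.\qed

\stat{Lemma 6.2.}{Let $v_j$ be entire solutions of $\det D^2v_j=g_j$ with $v_j(0)=0$ and $Dv_j(0)=0$, and let $t_j>0$. Along a subsequence, $t_j^{-1}v_j(T_jx)\to\frac12|x|^2$ locally uniformly for suitable linear maps $T_j$.}

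{\bf Proof.} Let $T_j$ normalize $\{v_j<t_j\}$. By \eqref{bal} the rescaled functions are locally bounded, so we may assume that they converge. The limit is non-negative, vanishes at $0$, and is at least $|x|/C$ for $|x|\geq C$. Thus its Monge--Amp\`ere measure is non-zero. By Lemma 6.1 and (F1), this measure is a multiple of $dx$. By (F3) the limit is a positive definite quadratic form, and it remains to compose $T_j$ with a fixed linear map.\qed

{\bf Proof of Theorem 1.3: uniqueness.} If uniqueness fails for every $\epsilon_0$, there are $g_j$ as above and distinct entire solutions $v_j,\bar v_j$, which vanish to first order at $0$ and have the same Hessian there.

{\bf Step 1: choice of scale.} Put
\[
\delta_j(t)=t^{-1}\max\{|v_j-\bar v_j|:\ v_j+\bar v_j\le t\}.
\]
This function is continuous, at most $1$, and $O(t^{1/2})$ as $t\to0$. So $t^{-1/4}\delta_j(t)$ has a positive maximum at some $t_j$.

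By Lemma 6.2 there are positive definite quadratic forms $P_j$ such that $v_j/t_j-P_j\to0$ uniformly on $\{P_j\le R\}$ for each $R$. There are similar forms $\bar P_j$ for $\bar v_j$. Divide both solutions by $t_j$, and change variables linearly so that $P_j+\bar P_j=|x|^2$. Keeping the same notation, we now have
\begin{equation}\label{scale}
\delta_j(t)\le t^{1/4}\delta_j(1)\quad\text{for all }t>0,
\end{equation}
and $v_j\to P_\infty$, $\bar v_j\to\bar P_\infty$ locally uniformly, where $P_\infty,\bar P_\infty$ are quadratic forms with sum $|x|^2$. For every $t$, $\delta_j(t)$ tends to $\max_{\Sp}|P_\infty-\bar P_\infty|$. By \eqref{scale} with $t<1$ this number is zero. Hence both $v_j$ and $\bar v_j$ tend to $\frac12|x|^2$. Their common right-hand side $G_j$ therefore tends to $1$ in the sense of Lemma 6.1.

Let $w_j=(\bar v_j-v_j)/\delta_j(1)$. By \eqref{scale},
\begin{equation}\label{wb}
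|w_j|\le(v_j+\bar v_j)^{5/4}\quad\text{in }\R^n .
\end{equation}
After exchanging $v_j$ and $\bar v_j$ if necessary, $w_j(x_j)=1$ for some $x_j\in B_2$.

{\bf Step 2: $w_j\to0$ almost everywhere.} We have $A_j^{kl}\partial_{kl}w_j=0$, where
\[
A_j=\int_0^1{\rm cof}\,D^2\big((1-\tau)v_j+\tau\bar v_j\big)\,d\tau
\]
is positive definite and divergence free. We claim that $A_j\to I$ in $L^1_{\rm loc}$.

The functions $\Delta v_j-nG_j^{1/n}$ are non-negative and tend to $0$ as distributions, hence in $L^1_{\rm loc}$. So along a subsequence, $\Delta v_j\to n$ and $\det D^2v_j\to1$ almost everywhere, which forces $D^2v_j\to I$. The same holds for $\bar v_j$, so $A_j\to I$ almost everywhere. Next, ${\rm tr}\,{\rm cof}\,D^2w$ is the coefficient of $\varsigma$ in the polynomial $\det(D^2w+\varsigma I)$. By (F1) it is weakly continuous in the convex function $w$, and so ${\rm tr}A_j\to n$ as distributions. By Scheff\'e's lemma this convergence holds in $L^1_{\rm loc}$. The claim follows since $|A_j|\le{\rm tr}A_j$.

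For a test function $\chi\geq0$ we have
\[
2\int\chi\,A_j^{kl}\partial_kw_j\partial_lw_j=\int w_j^2A_j^{kl}\chi_{kl}\le C .
\]
The cofactor map is monotone on positive matrices, so $A_j\geq\frac1n{\rm cof}\,D^2v_j\geq\frac{G_j}{n\Delta v_j}I$. By the Cauchy--Schwarz inequality, $\int\chi\,G_j^{1/2}|Dw_j|\le C$. Thus $w_j$ is bounded in $W^{1,1}_{\rm loc}$ outside a hyperplane, and we may assume that $w_j\to w$ almost everywhere.

Passing to the limit in $\int w_jA_j^{kl}\chi_{kl}=0$ shows that $w$ is harmonic in $\R^n$. By \eqref{wb}, $|w|\le|x|^{5/2}$ everywhere. So $w$ is a polynomial of degree at most two whose $2$-jet at $0$ vanishes. Hence $w=0$.

{\bf Step 3: contradiction.} We use the Alexandrov--Bakelman--Pucci argument. Let $|w_j|\le L$ on $B_3$, with $L\geq1$. Let $\psi_j\geq0$ be $v_j$ minus its tangent plane at $x_j$. For large $j$, $\psi_j\geq\frac14$ on $\partial(x_j+B_1)$. For $|q|\le\frac12$, the function
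\[
w_j-8L\psi_j+q\cdot(x-x_j)
\]
equals $1$ at $x_j$ and is negative on $\partial(x_j+B_1)$. At an interior maximum point we have
\[
w_j\geq\tfrac12,\qquad D(8L\psi_j-w_j)=q,\qquad D^2(8L\psi_j-w_j)\geq0 .
\]
By the arithmetic-geometric mean inequality, $v_j^{kl}\partial_{kl}w_j\geq0$ everywhere. A second application gives $\det D^2(8L\psi_j-w_j)\le(8L)^nG_j$ at the maximum point. The area formula yields
\[
|B_{1/2}|\le(8L)^n\int_{B_3\cap\{w_j\geq1/2\}}G_j .
\]
The right side tends to zero by Step 2. This contradiction proves uniqueness.\qed

{\bf Proof of Theorem 1.3: existence.} As in \cite{CW,JW}, we take a limit of Dirichlet problems. Let $\mathcal P\cong\R^{n(n+1)/2-1}$ be the set of positive definite matrices of determinant one. For $A\in\mathcal P$, $R>2$ and $\tau\in[0,1]$, solve $\det D^2v=g^\tau$ in $E=\{x\cdot Ax<R^2\}$ with zero boundary values, and subtract from $v$ its tangent plane at $0$. Define
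\[
\Phi_{R,\tau}(A)=g(0)^{-\tau/n}D^2v(0)\in\mathcal P .
\]
By (F1) and the implicit function theorem, this is continuous in $(A,\tau)$. Also $\Phi_{R,0}$ is the identity.

The pair $(g^\tau,\tau\gamma)$ satisfies the hypotheses of the theorem. If $\epsilon_0$ is small, there is $t_*$ with $\frac12E\subset S_{t_*}\Subset E$. Indeed, map $E$ linearly onto $B_1$. By Lemma 6.1 and (F1), a multiple of $v$ then tends uniformly to $\frac12|x|^2$ as $\epsilon_0\to0$, and this is uniform in $E$, $\tau$ and $g$.

Suppose that $\Phi_{R,\tau}(A)$ lies in a fixed compact subset of $\mathcal P$. Let $t_0$ be the largest $t$ with $S_t\subset B_1$. Since $R>2$, we have $t_0<t_*$. We claim that
\begin{equation}\label{ap}
B_{1/C}\subset S_{t_0}\subset B_1,\qquad C^{-1}\le t_0\le C,
\end{equation}
with $C$ independent of $A$, $R$ and $\tau$. Let $T$ normalize $S_{t_0}$. As $S_{t_0}$ touches $\partial B_1$, we have $\|T\|\approx1$. The function $|\det T|^{-2/n}(v\circ T-t_0)$ has right-hand side $g^\tau\circ T$, which is uniformly positive and bounded in $C^1$ on $T^{-1}S_{t_0}$. By (F2), $t_0$ and the eigenvalues of $T^tD^2v(0)T$ are comparable to $|\det T|^{2/n}$. So all singular values of $T$ are comparable to $1$, which gives \eqref{ap}.

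For fixed $R$, \eqref{ap} gives $B_{1/C}\subset E$, which confines $A$ to a compact subset of $\mathcal P$. Thus $\Phi_{R,\tau}$ is a proper homotopy. Hence $\Phi_{R,1}$ has degree one and is onto.

For each $R$, choose $A$ so that the solution with $\tau=1$ has the prescribed Hessian at $0$. By convexity $\frac12E\subset S_{t_*}\subset(t_*/t_0)B_1$, so $t_*\to\infty$ as $R\to\infty$. By \eqref{ap} and \eqref{bal}, the domains exhaust $\R^n$ and the solutions are locally bounded. A subsequence converges to an entire solution of \eqref{MA}. The convergence is smooth by (F2), so the limit has the prescribed $2$-jet at the origin.\qed

\begin{thebibliography}{99}
\small
\bibitem{A} B. Andrews, Classification of limiting shapes for isotropic curve flows, J. Amer. Math. Soc. 16 (2003), 443--459.
\bibitem{AR} B. Andrews, D. Rajpal, Affine boosted Gauss curvature flow, arXiv:2611.25390.
\bibitem{C1} L. Caffarelli, A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity, Ann. of Math. 131 (1990), 129--134.
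\bibitem{C2} L. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation, Ann. of Math. 131 (1990), 135--150.
\bibitem{C3} L. Caffarelli, Some regularity properties of solutions of Monge Amp\`ere equation, Comm. Pure Appl. Math. 44 (1991), 965--969.
\bibitem{CL} L. Caffarelli, Y.Y. Li, An extension to a theorem of J\"orgens, Calabi, and Pogorelov, Comm. Pure Appl. Math. 56 (2003), 549--583.
\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I, Comm. Pure Appl. Math. 37 (1984), 369--402.
\bibitem{CFL} S. Chen, Y. Feng, W. Liu, Uniqueness of solutions to the logarithmic Minkowski problem in $\R^3$, arXiv:2202.10074.
\bibitem{CCK} B. Choi, K. Choi, S. Kim, Translating surfaces under flows by sub-affine-critical powers of Gauss curvature, arXiv:2104.13186.
\bibitem{CCK2} B. Choi, K. Choi, S. Kim, Continuous family of surfaces translating by powers of Gauss curvature, arXiv:2402.17075.
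\bibitem{CCK3} B. Choi, K. Choi, S. Kim, Monge--Amp\`ere equations with right-hand sides of polynomial growth, arXiv:2404.01040.
\bibitem{CW} K.-S. Chou, X.-J. Wang, Entire solutions of the Monge--Amp\`ere equation, Comm. Pure Appl. Math. 49 (1996), 529--539.
\bibitem{CT} T. Collins, F. Tong, Boundary regularity of optimal transport maps on convex domains, arXiv:2507.05395.
\bibitem{DS} P. Daskalopoulos, O. Savin, On Monge--Amp\`ere equations with homogeneous right-hand sides, Comm. Pure Appl. Math. 62 (2009), 639--676.
\bibitem{F} A. Figalli, The Monge--Amp\`ere Equation and Its Applications, European Mathematical Society, 2017.
\bibitem{JW} H. Jian, X.-J. Wang, Existence of entire solutions to the Monge--Amp\`ere equation, Amer. J. Math. 136 (2014), 1093--1106.
\bibitem{JMSTX} T. Jin, C. Mooney, A. Sen, X. Tu, J. Xiong, Monotonicity, regularity and classification for the Monge--Amp\`ere obstacle problem, arXiv:2611.29855.
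\bibitem{KM} A. Kolesnikov, E. Milman, Local $L^p$-Brunn--Minkowski inequalities for $p<1$, Mem. Amer. Math. Soc. 277 (2022).
\bibitem{LL} Y. Liu, J. Lu, Remarks on uniqueness and nonuniqueness for the isotropic $L_p$-Minkowski problem with $p<-n$, arXiv:2611.22527.
\bibitem{M} A. Mielke, Reduction of quasilinear elliptic equations in cylindrical domains with applications, Math. Methods Appl. Sci. 10 (1988), 51--66.
\bibitem{S} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983), 525--571.
\bibitem{U} J. Urbas, Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers, Math. Ann. 311 (1998), 251--274.
\end{thebibliography}
\end{document}
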